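\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{example}[thm]{Example}
\newtheorem{defin}[thm]{Definition}

\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\bD}{\mathbb D}
\newcommand{\sD}{\mathscr D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gr}{\operatorname{gr}}
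\newcommand{\pH}{{}^p\!H}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sh}[1]{\langle #1\rangle}

\title[Generic rigidity of convolution]{Generic rigidity of convolution and\\ the spectra of algebraic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\ell$-adic complexes on an algebraic group, and more generally the kernels on $X\times X$ for a variety $X$, form a Grothendieck-Verdier category under convolution. It is usually not rigid. We prove that for sheaves coming from finite fields it becomes rigid, with $t$-exact convolution, once one discards the kernels that factor through varieties of smaller dimension, and that the unit object survives. Thus every connected algebraic group, commutative or not, has a tensor category of perverse sheaves.

We deduce a Sato-Tate law for spectra. The singular values of any matrix given by the trace function of a pure perverse kernel become equidistributed for compactly supported measures, whose moments are computed in this tensor category. This applies to every algebraic graph, including Cayley graphs of noncommutative groups.
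\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Main definitions}
Let $k$ be an algebraic closure of $\F_q$. Fix a prime $\ell\nmid q$ and an isomorphism $\ql\cong\mathbb C$. We write $K\sh i=K[i](i/2)$; this operation preserves weights, and over $k$ we ignore the twist. The \emph{constituents} of a complex are the simple subquotients of its perverse cohomology sheaves.

\begin{defin}
A simple perverse sheaf on a variety $S$ over $k$ is \emph{arithmetic} if it is isomorphic to its pullback by the Frobenius of some model of $S$ over a finite field. Let $\sD(S)\subset D^b_c(S,\ql)$ be the full subcategory of complexes whose constituents are arithmetic.
\end{defin}

The letters $X,Y,Z$ will denote smooth irreducible quasi-projective varieties, and $n=\dim X$. For any variety $S$ and any $A\in\sD(X\times S)$, $B\in\sD(S\times Z)$, let $A\boxtimes_SB$ be the tensor product of their pullbacks to $X\times S\times Z$. Let $p$ denote the projection to $X\times Z$.

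\begin{defin}
Objects of $\sD(X\times Y)$ are called \emph{kernels}. The \emph{convolution through $Y$} of $K\in\sD(X\times Y)$ and $L\in\sD(Y\times Z)$ is
\[
K*L=p_!(K\boxtimes_YL)\sh{-\dim Y}.
\]
Its unit $\De$ is the sheaf $\ql\sh n$ on the diagonal of $X\times X$.
\end{defin}

\begin{defin}
Let $\cN_d\subset\sD(X\times Z)$ be the thick subcategory generated by the complexes $p_!(A\boxtimes_SB)$, where $S$ is any variety of dimension $\le d$; put $\cN_{-1}=0$. The \emph{level} of a kernel is the least $d$ such that it lies in $\cN_d$. A kernel on $X\times X$ is \emph{negligible} if its level is less than $n$.
\end{defin}

\begin{defin}
Suppose that $X$ and a mixed complex $K$ on $X\times X$ are defined over $\F_q$. For $m\ge1$, let $t_{K,m}$ be the trace function of $K$ over $\F_{q^m}$. The \emph{matrix of $K$} over $\F_{q^m}$ is
\[
T_m(K)=(-1)^nq^{nm/2}\bigl(t_{K,m}(x,y)\bigr)_{x,y\in X(\F_{q^m})}.
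\]
\end{defin}

By the trace formula, $T_m(K*L)=T_m(K)T_m(L)$ and $T_m(\De)=1$.

\subsection{Main examples}

\begin{example}\label{ex:diag}
A lisse sheaf on $X$ gives a kernel supported on the diagonal. Its matrices are diagonal, and their entries are the traces of Frobenius.
\end{example}

\begin{example}\label{ex:group}
Let $G$ be a connected algebraic group. For $M\in\sD(G)$ let $\kappa(M)$ be the pullback of $M\sh{\dim G}$ under $(x,y)\mapsto xy^{-1}$. The functor $\kappa:\sD(G)\to\sD(G\times G)$ is $t$-exact and monoidal for convolution with compact support. We call $M$ \emph{negligible} if $\kappa(M)$ is. The matrix $T_m(\kappa(M))$ is the operator of convolution by $t_{M,m}$ on the regular representation of $G(\F_{q^m})$.
\end{example}

\begin{example}\label{ex:radon}
The intersection cohomology complex of a subvariety of $X\times X$ gives, up to a small error, the normalized adjacency matrix of an algebraic graph. For the incidence of points and lines in the projective plane, all singular values but one are equal to $1$, and the last is about $q^{m/2}$. So their distribution converges, while its moments of order $>4$ diverge. The exceptional singular value comes from a kernel of level $0$.
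\end{example}

\subsection{Subject of this work}
Boyarchenko and Drinfeld \cite{BD} showed that convolution makes the derived category of a group, or of a groupoid such as $X\times X$, into a Grothendieck-Verdier category. In our cases the unit is dualizing, so these are \emph{r-categories} in their terminology. Such a category has a second product $\odot$ and a morphism $K*L\to K\odot L$, and it is rigid if and only if this morphism is always invertible. For a group this happens only if the group is proper \cite[\S3]{BD}. Our first theorem says that the failure of rigidity is always negligible.

\begin{thmA}
Let $\sD$ be $\sD(X\times X)$ or $\sD(G)$. The negligible objects form a two-sided ideal, which is closed under taking constituents and does not contain the unit. The quotient of $\sD$ by this ideal is rigid, and its convolution is $t$-exact.
\end{thmA}

So the perverse sheaves modulo the negligible ones form a rigid abelian monoidal category, which we denote by $\cT(X\times X)$ or $\cT(G)$. Our second theorem says that it controls spectra. Write $K^\vee$ for the transpose of the Verdier dual of $K$.

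\begin{thmB}
Let $M$ be a perverse sheaf on $X\times X$ over $\F_q$, pure of weight $0$. As $m\to\infty$, the distribution of the singular values of $T_m(M)$ is asymptotic to a probability measure $\nu_m$, supported in a bounded interval independent of $m$, with
\[
\int x^{2j}\,d\nu_m=\Tr\Bigl(\Fr^m,\ \Hom_{\cT(X\times X)}\bigl(\De,(M^\vee*M)^{*j}\bigr)\Bigr).
\]
\end{thmB}

The full statements are Theorems~\ref{t:rigid} and~\ref{t:equi}. The latter treats any self-adjoint noncommutative polynomial in several kernels. Corollary~\ref{c:graph} is a version whose statement involves no sheaves.

Example~\ref{ex:radon} shows that Theorem B cannot be proved by computing the moments of $T_m(M)$. Negligible terms dominate these moments, and one must show that they do not affect most of the spectrum. This is Theorem~\ref{t:small}.

\subsection{Relation to earlier work}
For \emph{commutative} groups, a Tannakian quotient of the category of perverse sheaves was constructed by Gabber and Loeser \cite{GL} for tori and by Kr\"amer and Weissauer \cite{KW} for abelian varieties. Katz \cite{Katz} deduced an equidistribution theorem for $\mathbb G_m$. Forey, Fres\'an and Kowalski \cite{FFK} obtained both the quotient and the equidistribution theorem for all connected commutative groups over finite fields. These works use twists by characters to define negligible objects and to prove vanishing theorems. Characters do not suffice for noncommutative groups or for general kernels, and we know of no earlier form of Theorem A or B in that generality.

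Theorem B includes the distribution of values in these commutative theorems and, by Example~\ref{ex:diag}, in Deligne's theorem \cite[\S3.5]{Weil2}. We do not recover their refinements to conjugacy classes, and we give no rate of convergence. The characteristic is fixed throughout, and we say nothing about sheaves that are not arithmetic.

Rigidity theorems for abstract r-categories were proved by Etingof and Penneys \cite{EP} and by McRae \cite{McRae}. They assume a braiding, which our categories do not have. Matrices of trace functions were studied by Kontsevich \cite{Ko}. The separation of a part of bounded rank from such a matrix, which corresponds to level $0$, underlies Tao's algebraic regularity lemma \cite{Tao}.

Two ideas in the proofs come from elsewhere. The analysis at infinity in \S\ref{s:boundary} uses the fact, due to Orgogozo \cite{Org} and in the form we need to Hansen and Scholze \cite{HS}, that nearby cycles become well behaved after an alteration of the base. The number $n-d$ attached to a kernel of level $d$, and the local units of Proposition~\ref{p:unit}, are modeled on Lusztig's $a$-function and distinguished involutions \cite{Lu}.

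\subsection{Structure of the article}
Part 1 contains all the statements and the shorter proofs. After some formal preliminaries in \S\ref{s:first}, we study the filtration by level in \S\ref{s:level} and deduce Theorem A in \S\ref{s:rigid}. In \S\ref{s:small} we estimate the matrices of negligible kernels, and in \S\ref{s:equi} we prove Theorem B. Part 2 contains the two longer arguments, namely the proofs of Propositions~\ref{p:boundary} and~\ref{p:unit}.

\part{Statements and short proofs}

\section{First properties of kernels}\label{s:first}

\subsection{Arithmetic sheaves}
The categories $\sD(S)$ are stable under the six operations and nearby cycles, since these functors commute with Frobenius. We use the theory of weights of \cite[\S5]{BBD}, and the following consequence of Lafforgue's theorem (\cite[\S VII]{Laf}, \cite[\S1]{De12}). If $S$ is defined over $\F_{q^r}$ and a simple perverse sheaf on $S$ is fixed by $\Fr^r$, then it comes from a perverse sheaf over $\F_{q^r}$ which is pure of weight $0$.

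Sheaves are over $k$ unless a finite field is mentioned. The level of a sheaf over a finite field is the level of its pullback to $k$.

\subsection{The second convolution}
Put $A\boxtimes^!_SB=\bD(\bD A\boxtimes_S\bD B)$, where $\bD$ is Verdier duality. For $K\in\sD(X\times Y)$ and $L\in\sD(Y\times Z)$ put
\[
K\odot L=(L^\vee*K^\vee)^\vee=p_*(K\boxtimes^!_YL)\sh{\dim Y}.
\]

\begin{rems}\label{r:formal}
\begin{enumerate}[(i)]
\item The adjunctions for $p_!$ and $\otimes$ give, for $M\in\sD(X\times Z)$,
\begin{equation}\label{e:adj}
\Hom(K*L,M)=\Hom\bigl(K,\ (M\odot L^\vee)\sh{\dim Y-\dim Z}\bigr).
\end{equation}
In particular $\sD(X\times X)$ is an r-category with duality $K\mapsto K^\vee$. Up to a shift, this is \cite[Example 2.2]{BD} for the groupoid $X\times X$.

\item Let $\delta$ be the embedding $X\times Y\times Z\to X\times Y\times Y\times Z$. Then $K\boxtimes_YL=\delta^*(K\boxtimes L)$ and $K\boxtimes^!_YL=\delta^!(K\boxtimes L)$. The morphisms $\delta^*\sh{-\dim Y}\to\delta^!\sh{\dim Y}$ and $p_!\to p_*$ define
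\[
\vp:K*L\longrightarrow K\odot L .
\]
Under adjunction $\vp$ corresponds to the morphism induced by the evaluation pairing of $K$ with $\bD K$. So on $X\times X$ it is the canonical morphism of \cite[\S3.1]{BD}; compare \cite[Example 3.3]{BD}.

\item The functor $\kappa$ of Example~\ref{ex:group} is a shifted smooth pullback with connected fibers. It preserves simple perverse sheaves and weights, commutes with duality, and takes the canonical morphism $M*N\to M\odot N$ of $\sD(G)$ to $\vp$.
\end{enumerate}
\end{rems}

\begin{lem}\label{l:estimates}
Let $K$ and $L$ be perverse.
\begin{enumerate}[$($a$)$]
\item If $Y$ is affine, then $K*L\in{}^p\sD^{\ge0}$ and $K\odot L\in{}^p\sD^{\le0}$.
\item If $K$ and $L$ are pure of weight $0$ over a finite field, then $K*L$ has weights $\le0$ and $K\odot L$ has weights $\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of $\delta$ is locally defined by $\dim Y$ equations, so $\delta^*[-\dim Y]$ is left $t$-exact. If $Y$ is affine, so is $p_!$, by Artin's theorem. Both $\delta^*$ and $p_!$ preserve upper bounds on weights. The statements about $\odot$ follow by duality.
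\end{proof}

\section{The filtration by level}\label{s:level}

Convolution is associative, so $\cN_d$ is stable under $*$ with any kernel, on either side. The geometric input of this article is the next statement.

\begin{prop}\label{p:boundary}
For all $K\in\sD(X\times Y)$ and $L\in\sD(Y\times Z)$, the cone of $\vp:K*L\to K\odot L$ has level less than $\dim Y$. Each $\cN_d$ is stable under Verdier duality.
\end{prop}

The proof is in \S\ref{s:boundary}. It follows that $\cN_d$ is also stable under $\odot$ with any kernel. So $*$, $\odot$, $\vee$ and the adjunction \eqref{e:adj} descend to the Verdier quotients
\[
\cQ_d(X\times Z)=\sD(X\times Z)/\cN_{d-1}.
\]
Part (a) of the next proposition, for $d-1$, shows that the perverse $t$-structure descends to $\cQ_d$, and that its heart is the corresponding Serre quotient (see \cite[\S3.6]{GL}).

\begin{prop}\label{p:level}
Let $d\ge0$.
\begin{enumerate}[$($a$)$]
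\item A kernel has level $\le d$ if and only if all its constituents do.
\item Let $\dim Y=d$. In $\cQ_d$, the two convolutions through $Y$ agree, are $t$-exact, and take simple perverse sheaves to semisimple ones. If $K$ and $L$ are perverse and pure of weight $0$ over a finite field, then each constituent of $K*L$ outside $\cN_{d-1}$ has weight $0$.
\item Every simple perverse sheaf of level $d$ is a direct summand in $\cQ_d$ of a convolution $A*B$ through some $Y$ of dimension $d$, where $A$ and $B$ are simple perverse sheaves.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $d$, so we may assume that $\cQ_d$ has its $t$-structure.

We begin with (b). The convolutions agree by Proposition~\ref{p:boundary}. Replacing $Y$ by a dense affine open subset does not change $K*L$ in $\cQ_d$, so $t$-exactness follows from Lemma~\ref{l:estimates}(a). Let $K$ and $L$ be perverse and pure of weight $0$ over a finite field. Since $\vp$ is defined over that field, Lemma~\ref{l:estimates}(b) gives the statement about weights. Hence $K*L$ is isomorphic in $\cQ_d$ to $\gr^W_0\pH^0(K*L)$, which is semisimple over $k$ by \cite[5.3.8]{BBD}. This applies to all simple $K$ and $L$, because they are arithmetic.

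By stratification and d\'evissage, $\cN_d$ is generated by $\cN_{d-1}$ and the convolutions $A*B$ as in (c). Let $P_1,\dots,P_r$ be the constituents of $A*B$ outside $\cN_{d-1}$, with multiplicities. By (b), $\bigoplus P_i\cong A*B$ in $\cQ_d$. So $\bigoplus P_i$ lies in $\cN_d$, and so does each $P_i$. Every constituent of an object of $\cN_d$ is a constituent of one of the generators. This proves (a) and (c).
\end{proof}

It is not yet clear that any kernel on $X\times X$ has level $n$. The next proposition settles this.

\begin{prop}\label{p:vanishing}
Let $E$ be a simple perverse sheaf on $X\times X$ of level $d$. Then $\Hom_{\cQ_d}(\De,E[j])=0$ for $j<n-d$. In particular, $\De$ is not negligible.
\end{prop}

\begin{proof}
By Proposition~\ref{p:level}, $E$ is a summand in $\cQ_d$ of $A\odot B$, where $A$ and $B$ are perverse and the convolution is through a variety of dimension $d$. Apply \eqref{e:adj} with $K=\De$ and $L=B^\vee$. We get
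\[
\Hom_{\cQ_d}\bigl(\De,(A\odot B)[j]\bigr)=\Hom_{\cQ_d}\bigl(B^\vee,A[j-n+d]\bigr),
\]
which vanishes for $j<n-d$. If $\De$ had level $d<n$, then it would be nonzero in $\cQ_d$, and taking $E=\De$, $j=0$ would give a contradiction.
\end{proof}

\section{Rigidity modulo negligible objects}\label{s:rigid}

\begin{thm}\label{t:rigid}
Let $\sD$ be $\sD(X\times X)$, or $\sD(G)$ for a connected algebraic group $G$. Let $\cN\subset\sD$ be the subcategory of negligible objects.
\begin{enumerate}[$($i$)$]
\item $\cN$ is a thick two-sided ideal. It is closed under duality and under taking constituents, and it does not contain the unit.
\item The monoidal category $\sD/\cN$ is rigid, and its convolution is $t$-exact.
\item The heart $\cT$ of $\sD/\cN$ is a rigid abelian monoidal category with simple unit, whose objects have finite length. The product of two semisimple objects of $\cT$ is semisimple.
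\end{enumerate}
\end{thm}

\begin{proof}
For $X\times X$, statement (i), the $t$-exactness and the semisimplicity are contained in Propositions~\ref{p:boundary}--\ref{p:vanishing}. They pass to $G$ by Remark~\ref{r:formal}(iii). By (i), the quotient $\sD/\cN$ is again an r-category. Its canonical morphisms $K*L\to K\odot L$ are invertible by Proposition~\ref{p:boundary}, so it is rigid by \cite[Corollary 3.6]{BD}. Duality preserves the heart, so $\cT$ is rigid as well.
\end{proof}

\begin{rem}
The category $\cT(G)$ admits no braiding if $G$ is noncommutative, since the delta sheaves at the points of $G(k)$ are pairwise non-isomorphic invertible objects of it.
\end{rem}

\section{The matrices of negligible kernels}\label{s:small}

In \S\S\ref{s:small}--\ref{s:equi} the variety $X$ is defined over $\F_q$. Let $\tau$ be the normalized trace on square matrices, so that $\tau(1)=1$, and put $\|T\|_2^2=\tau(T^*T)$.

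\begin{lem}\label{l:standard}
Let $P$ be a perverse sheaf on $X\times X$ over $\F_q$, pure of weight $0$. Then $T_m(P^\vee)=T_m(P)^*$ and $\|T_m(P)\|_2=O(1)$. If $P$ is geometrically simple and not geometrically isomorphic to $\De$, then $\tau(T_m(P))\to0$.
\end{lem}

\begin{proof}
The first formula is a theorem of Gabber, see \cite[Lemma 1.8.1]{MMP}. The sheaf $\mathcal H^{-j}(P)$ has weights $\le-j$, and its support has dimension $\le j$. So $\sum_{x,y}|t_{P,m}(x,y)|^2=O(1)$, which is the second statement.

The contribution of $\mathcal H^{-j}(P)$ to $\tau(T_m(P))$ is $O(q^{(i-(n+j)/2)m})$, where $i\le\min(j,n)$ is the dimension of the intersection of its support with the diagonal. This tends to $0$ unless $i=j=n$. For geometrically simple $P$, the latter case occurs only if $P$ is supported on the diagonal. Then $P$ is generically a geometrically irreducible nonconstant local system, whose $H^{2n}_c$ vanishes, and Deligne's bound applies.
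\end{proof}

The matrix of $p_!(A\boxtimes_SB)$ has rank at most $|S(\F_{q^m})|$. But a negligible simple kernel is only a direct summand of such a complex, and a bound for the rank of a sum says nothing about its terms. The following proposition lets us isolate one term.

\begin{prop}\label{p:unit}
Let $P$ be a geometrically simple perverse sheaf on $X\times X$ over $\F_q$, pure of weight $0$ and of level $d<n$. Put $c=n-d$. There is a geometrically simple perverse sheaf $D$ on $X\times X$ over $\F_q$, pure of weight $0$, with the following properties.
\begin{enumerate}[$($a$)$]
\item $\pH^j(D*P)$ has level less than $d$ for $j>c$.
\item $\pH^c(D*P)$ has exactly one geometric constituent of level $d$, counted with multiplicity. It is isomorphic to $P$ and has weight $c$.
\end{enumerate}
\end{prop}

The proof is in \S\ref{s:unit}.

\begin{thm}\label{t:small}
Let $K$ be a mixed complex on $X\times X$ over $\F_q$, of level $\le d<n$. For all $s>0$ and $\eps>0$, the number of singular values of $T_m(K)$ that exceed $q^{-sm}$ is $O(q^{(d+\eps)m})$.
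\end{thm}

\begin{proof}
For each arithmetic simple perverse sheaf $P$ on $X\times X$, let $r$ be the least positive integer such that $\Fr^r$ fixes $P$. Choose a structure of weight $0$ on $P$ over $\F_{q^r}$. This defines $T_m(P)$ for $r\mid m$, and we put $T_m(P)=0$ for other $m$. For a mixed complex $K$ over a finite field, and for all $m$ such that $T_m(K)$ is defined,
\begin{equation}\label{e:expand}
T_m(K)=\sum_Pa_{P,m}T_m(P),\qquad a_{P,m}=O(q^{w_Pm/2}).
\end{equation}
The sum is over the geometric constituents of $K$, and $w_P$ is the largest weight with which $P$ occurs. By Proposition~\ref{p:level}(a) and induction on $d$, it suffices to treat the sequences $T_m(P)$ for $P$ simple of level $d$. We may assume the theorem for smaller levels, over all finite extensions of $\F_q$.

Fix $0<\eps<1$ and put $c=n-d$. For a sequence of matrices $a=(a_m)$, write $a\preceq\sigma$ if $a_m$ is the sum of a matrix of rank $O(q^{(d+\eps)m})$ and a matrix of operator norm $O(q^{\sigma m})$. If $a\preceq\sigma$ and $b\preceq\sigma'$, then $ab\preceq\sigma+\sigma'$ and $a+b\preceq\max(\sigma,\sigma')$. By Lemma~\ref{l:standard}, the squares of the singular values of $T_m(E)$ have sum $O(q^{nm})$ for every simple $E$. Hence
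\begin{equation}\label{e:cheb}
T(E)\preceq(c-\eps)/2 .
\end{equation}

Suppose that $T(P')\preceq\sigma$ for all simple $P'$ of level $d$; by \eqref{e:cheb} this holds for some $\sigma$. Let $P$ be one of them, and apply Proposition~\ref{p:unit} over its field of definition $\F_{q^r}$. The sheaf $\pH^j(D*P)$ has weights $\le j$. So for $r\mid m$ we get
\[
T_m(D)T_m(P)=\alpha_mT_m(P)+\sum_{P'}a_{P',m}T_m(P')+R_m .
\]
Here $|\alpha_m|=q^{cm/2}$, the finite sum is over simple sheaves of level $d$, and $a_{P',m}=O(q^{(c-1)m/2})$. The term $R_m$ collects the constituents of smaller level, so $R\preceq\sigma'$ for every $\sigma'$. Dividing by $\alpha_m$ and using \eqref{e:cheb} for $E=D$, we find
\[
T(P)\preceq\max(\sigma-\eps/2,\ \sigma-1/2)=\sigma-\eps/2 .
\]
This holds for all $P$ of level $d$. Repeating the argument, we get $T(P)\preceq\sigma$ for every real $\sigma$.
\end{proof}

\section{Equidistribution of spectra}\label{s:equi}

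\subsection{The statement}
Let $M_1,\dots,M_r$ be perverse sheaves on $X\times X$ over $\F_q$, pure of weight $0$. For a word $w$ in the letters $z_i,z_i^*$, let $M_w$ be the corresponding convolution of the $M_i$ and $M_i^\vee$.

By Proposition~\ref{p:level}(b) and induction on the length of $w$, all non-negligible constituents of $M_w$ lie in $\gr_0^W\pH^0(M_w)$. This sheaf is geometrically semisimple. So over $\F_q$ it is the direct sum of a negligible sheaf and a sheaf $M_w^\natural$ without negligible constituents. Put
\[
\Inv(w)=\Hom_{\cT}(\De,M_w)=\Hom(\De,M_w^\natural),
\]
the last $\Hom$ being taken over $k$. Frobenius acts on $\Inv(w)$ with eigenvalues of absolute value $1$. Put $\theta_m(w)=\Tr(\Fr^m,\Inv(w))$, and extend $\theta_m$ linearly to noncommutative polynomials.

\begin{thm}\label{t:equi}
Let $f$ be a self-adjoint noncommutative polynomial in the $z_i,z_i^*$. Let $\mu_m$ be the uniform probability measure on the eigenvalues, counted with multiplicity, of the Hermitian matrix $f(T_m(M_1),\dots,T_m(M_r))$. There is a real number $R$ with the following properties.
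\begin{enumerate}[$($i$)$]
\item For each $m$ there is a unique probability measure $\nu_m$ on $[-R,R]$ such that $\int x^j\,d\nu_m=\theta_m(f^j)$ for all $j\ge0$.
\item $\int h\,d\mu_m-\int h\,d\nu_m\to0$ for every bounded continuous function $h$.
\end{enumerate}
\end{thm}

Theorem B is the case $f=z^*z$, after the change of variable $x\mapsto\sqrt x$.

\begin{proof}
Call a sequence of matrices \emph{null} if, for each $\eps>0$, the proportion of their singular values exceeding $\eps$ tends to $0$. By Weyl's inequalities, adding a null Hermitian sequence to a Hermitian sequence does not change the weak limits of its spectral measures.

\smallskip\noindent\emph{Step 1.} Put $a_m=f(T_m(M_1),\dots,T_m(M_r))$. If $f^j=\sum c_ww$, put $b_{j,m}=\sum c_wT_m(M_w^\natural)$. Since $a_m^j=\sum c_wT_m(M_w)$, Theorem~\ref{t:small} shows that $a_m^j-b_{j,m}$ is null. The matrix $b_{j,m}$ is Hermitian, because $M_{w^*}$ and $M_w^\vee$ are isomorphic over $\F_q$ modulo negligible objects. By Lemma~\ref{l:standard} and \eqref{e:expand}, for fixed $j$ we have
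\begin{equation}\label{e:b}
\|b_{j,m}\|_2=O(1),\qquad \tau(b_{j,m})=\theta_m(f^j)+o(1).
\end{equation}
The case $j=1$ shows that the sequence $\mu_m$ is tight.

\smallskip\noindent\emph{Step 2.} We use the complexity $\mathrm c$ of a complex, defined in \cite{QST}. By \cite[Theorem 6.8]{QST}, $\mathrm c(K*L)\le C\,\mathrm c(K)\,\mathrm c(L)$, where $C$ depends only on $X$ and its projective embedding. By \cite[Theorem 6.15]{QST}, the number of constituents of $K$ is $O(\mathrm c(K))$. So $\dim\Inv(w)$ grows at most exponentially in the length of $w$. Hence there is $R$ such that $|\theta_m(f^j)|\le R^j$ for all $j$ and $m$.

\smallskip\noindent\emph{Step 3.} Consider a sequence of integers $m\to\infty$ along which $\theta_m(f^j)$ has a limit $s_j$ for each $j$. Let $\mu$ be a weak limit point of the $\mu_m$ along it, and pass to a subsequence converging to $\mu$. By Step 1, the spectral measures of $b_{j,m}$ converge to the image of $\mu$ under $x\mapsto x^j$. Their second moments are bounded by \eqref{e:b}, so their first moments converge as well. Thus $\int x^j\,d\mu$ exists and equals $s_j$. By Step 2, $\mu$ is supported in $[-R,R]$, so it is determined by the $s_j$. Therefore the $\mu_m$ converge to $\mu$ along the original sequence.

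\smallskip\noindent\emph{Step 4.} The eigenvalues of Frobenius on all the spaces $\Inv(w)$ form a countable subset of the unit circle. By Dirichlet's approximation theorem and a diagonal argument, there are $m_i\to\infty$ such that $\alpha^{m_i}\to1$ for all these eigenvalues $\alpha$. Step 3, applied to the sequence $m+m_i$, gives the measure $\nu_m$ of (i). Any sequence $m\to\infty$ has a subsequence as in Step 3, and along it $\mu_m$ and $\nu_m$ have the same limit. This proves (ii).
\end{proof}

\subsection{Consequences}

\begin{cor}\label{c:average}
In the situation of Theorem~\ref{t:equi}, the averages $\frac1N\sum_{m\le N}\mu_m$ converge weakly to a compactly supported probability measure. If all eigenvalues of Frobenius on the spaces $\Inv(w)$ equal $1$, then the $\mu_m$ themselves converge.
\end{cor}

\begin{proof}
The moments of $\nu_m$ are linear combinations of sequences $\alpha^m$ with $|\alpha|=1$, so their averages converge. In the second case they are constant.
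\end{proof}

\begin{cor}\label{c:dichotomy}
Let $M$ be geometrically simple and pure of weight $0$, and let $\nu_m$ be as in Theorem B. If $M$ is negligible, then $\nu_m$ is the delta measure at $0$. Otherwise $\int x^2\,d\nu_m=1$ for all $m$.
\end{cor}

\begin{proof}
By rigidity, $\Hom_\cT(\De,M^\vee*M)=\Hom_\cT(M,M)$. This is zero if $M$ is negligible, and is spanned by the identity otherwise.
\end{proof}

So negligibility can be read off from the spectrum. The same two corollaries give the following elementary statement.

\begin{cor}\label{c:graph}
Let $S\subset X\times X$ be a geometrically irreducible subvariety over $\F_q$, of dimension $n+e$. Let $u$ be a regular function and $v$ an invertible function on $S$. Let $\psi$ and $\chi$ be characters of $\F_q$ and $\F_q^\times$. Define a matrix $A_m$, with rows and columns indexed by $X(\F_{q^m})$, by
\[
A_m(x,y)=q^{-em/2}\,\psi\bigl(\Tr_{\F_{q^m}/\F_q}u(x,y)\bigr)\,\chi\bigl(N_{\F_{q^m}/\F_q}v(x,y)\bigr)
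\]
for $(x,y)\in S$, and by $A_m(x,y)=0$ elsewhere. Then the distributions of the singular values of $A_m$ and of the eigenvalues of $A_m+A_m^*$ are asymptotic to measures supported in a fixed bounded interval, and their averages over $m\le N$ converge. The limit for the singular values is either the delta measure at $0$ or has second moment $1$.
\end{cor}

\begin{proof}
Let $M$ be the intermediate extension of $(u^*\mathcal L_\psi\otimes v^*\mathcal L_\chi)\sh{n+e}$ from the smooth locus of $S$. The matrices $A_m$ and $(-1)^eT_m(M)$ have the same entries on this locus. By the support conditions for an intermediate extension, $\|A_m-(-1)^eT_m(M)\|_2\to0$. So the difference is null, and Theorem~\ref{t:equi} and its corollaries apply.
\end{proof}

\begin{example}
Let $C$ be a geometrically irreducible subvariety of dimension $e>0$ in a connected algebraic group $G$, for instance a curve in $SL_2$. Take $S=\{(x,y):xy^{-1}\in C\}$ and trivial characters. Then $A_m+A_m^*$ is the normalized adjacency matrix of the Cayley graph of $G(\F_{q^m})$ with respect to $C(\F_{q^m})$. The trivial representation makes the $2j$-th moment of its spectrum diverge as soon as $ej>\dim G$. Nevertheless, a proportion tending to $1$ of its eigenvalues lie in a fixed interval, and their distribution is computed in $\cT(G)$.
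\end{example}

\part{The two longer proofs}

\section{Proof of Proposition~\ref{p:boundary}}\label{s:boundary}

\subsection{Formulating the main lemma}
Fix $X$ and $Z$. For a morphism of varieties $g:S'\to S$, we also write $g$ for the induced morphism $X\times S'\times Z\to X\times S\times Z$. A \emph{product over $S$} is a complex of the form $A\boxtimes_SB$. Let $\cP_d(S)\subset\sD(X\times S\times Z)$ be the thick subcategory generated by the complexes $g_!F$, where $g:S'\to S$ is a morphism with $\dim S'\le d$ and $F$ is a product over $S'$. Thus $\cP_d(\mathrm{pt})=\cN_d$.

The categories $\cP_d$ are stable under the functors $g_!$. By base change they are also stable under restriction to locally closed subvarieties of $S$. So membership in $\cP_d(S)$ can be checked on the strata of a stratification of $S$, and hence Zariski locally. Write $c_g(F)$ for the cone of $g_!F\to g_*F$.

\begin{lem}\label{l:main}
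Let $g:S'\to S$ be a morphism of varieties and let $d\ge0$.
\begin{enumerate}[$($a$)$]
\item If $\dim S'\le d$ and $F$ is a product over $S'$, then $c_g(F)\in\cP_{d-1}(S)$.
\item $g_*$ takes $\cP_d(S')$ to $\cP_d(S)$.
\end{enumerate}
\end{lem}

\subsection{Deducing the proposition from the lemma}
We use induction on $d=\dim Y$, and assume that $\cN_{d-1}$ is stable under duality. We abbreviate ``universally locally acyclic'' to ULA.

By \cite[Th\'eor\`eme 2.13]{fin}, there is a dense open $U\subset Y$ over which $K$ and $L$ are ULA. Then $K\boxtimes L$ is ULA over $U\times U$, so the morphism $(K\boxtimes_UL)\sh{-d}\to(K\boxtimes^!_UL)\sh d$ is invertible. Put $F=(K\boxtimes_UL)\sh{-d}$. We obtain morphisms
\[
p_!F\longrightarrow K*L\overset{\vp}{\longrightarrow}K\odot L\longrightarrow p_*F,
\]
whose composition forgets supports. The cone of the first lies in $\cN_{d-1}$, since it is the contribution of $Y\setminus U$. The cone of the third is dual to a complex of the same kind, so it also lies in $\cN_{d-1}$. The cone of the composition lies in $\cN_{d-1}$ by Lemma~\ref{l:main}(a). Hence so does the cone of $\vp$.

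Finally, $\cN_d$ is generated by $\cN_{d-1}$ and the convolutions $K*L$ through varieties of dimension $d$. The dual of $K*L$ is $\bD K\odot\bD L$, which agrees with $\bD K*\bD L$ modulo $\cN_{d-1}$. So $\cN_d$ is stable under duality. \qed

\subsection{Extension after an alteration}
Let $\Lambda$ be a finite field of characteristic $\ell$. We use three facts about ULA complexes of $\Lambda$-modules.
\begin{enumerate}[(U1)]
\item Over a valuation ring with algebraically closed fraction field, every constructible complex on the generic fiber of a separated scheme of finite presentation extends to a ULA complex \cite[Theorem 4.1]{HS}.
\item A ULA complex over a filtered limit of affine bases descends to a ULA complex at a finite stage \cite[\S3]{HS}.
\item If $F$ is ULA over $S$, $j:U\to S$ is an open embedding and $E$ is a constructible complex on $U$, then $F\otimes j_*E\to j_*(j^*F\otimes E)$ is invertible \cite[Appendice]{fin}.
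\end{enumerate}

\begin{lem}\label{l:extend}
Let $U$ be a dense open subset of an irreducible variety $S$. Let $A$ and $B$ be constructible complexes of $\Lambda$-modules on $X\times U$ and $U\times Z$. After shrinking $U$ we may assume that $U$ is smooth, and there is an alteration $\pi:S_1\to S$ such that
\begin{enumerate}[$($i$)$]
\item $S_1$ is smooth, and the complement of $U_1=\pi^{-1}(U)$ is a strict normal crossings divisor;
\item Zariski locally on $S_1$, the pullbacks of $A$ and $B$ extend from $U_1$ to complexes that are ULA over $S_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the valuation rings of an algebraic closure of $k(S)$ that have a center on $S$. They form a quasi-compact space, which is the limit of the alterations of $S$. Each of them is a filtered colimit of coordinate rings of affine open subsets of alterations. By (U1) and (U2), it therefore has a center in an open subset of an alteration over which the generic fibers of $A$ and $B$ have ULA extensions. Finitely many of these open subsets suffice, and their preimages cover a common alteration $S_0$.

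Shrink $U$ so that it is smooth and all these extensions agree with $A$ and $B$ over its preimage. Now apply de Jong's theorem \cite[Theorem 4.1]{dJ} to $S_0$ and the preimage of $S\setminus U$. The ULA property is preserved by base change.
\end{proof}

\subsection{Proof of Lemma~\ref{l:main}}
We use induction on $d$. If $d=0$, then $g$ is finite in (a), so $c_g(F)=0$. For any $d$, statement (b) follows from (a) and from (b) for $d-1$. Indeed, on a generator $h_!F$ of $\cP_d(S')$ we have
\[
g_*h_!F\cong g_*h_*F\cong(gh)_!F\quad\text{modulo }\cP_{d-1}(S).
\]
So let us prove (a), assuming the lemma for $d-1$. By compactifying $g$, we may assume that it is a dense open embedding $j:U\to S$, with $\dim S\le d$. Let $F=A\boxtimes_UB$.

\subsubsection{Shrinking $U$}
Let $j':U'\to U$ be a dense open embedding, and suppose that $c_{jj'}(F|_{U'})\in\cP_{d-1}$. We claim that then $c_j(F)\in\cP_{d-1}$.

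By restriction, $c_{j'}(F|_{U'})\in\cP_{d-1}$. So $j_*c_{j'}(F|_{U'})\in\cP_{d-1}$ by induction. The composition
\[
(jj')_!F|_{U'}\longrightarrow j_*j'_!F|_{U'}\longrightarrow(jj')_*F|_{U'}
\]
now shows that $c_j(j'_!F|_{U'})\in\cP_{d-1}$. The cone of $j'_!F|_{U'}\to F$ lies in $\cP_{d-1}$, and $j_!$ and $j_*$ preserve $\cP_{d-1}$. The claim follows.

We may therefore shrink $U$ at will. In particular we may assume that $U$ is smooth and, treating its components separately, that $S$ is irreducible.

\subsubsection{Altering $S$}
Choose models of $A$ and $B$ over the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$, and let $\Lambda$ be its residue field. A subscript $\Lambda$ will denote derived reduction. Apply Lemma~\ref{l:extend} to $A_\Lambda$ and $B_\Lambda$.

Since $U$ and $U_1$ are smooth, the trace morphism shows that $\ql$ is a direct summand of $\pi_*\ql$ on $U$. So $F$ is a direct summand of $\pi_*\pi^*F$. As $\pi$ is proper, $c_j(F)$ is a direct summand of $\pi_*c_{j_1}(\pi^*F)$, where $j_1:U_1\to S_1$ is the inclusion.

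Thus we may replace $S$ by $S_1$ and work locally on it. We may then assume that $S$ is smooth, that $S\setminus U$ is a strict normal crossings divisor whose components have global equations, and that $A_\Lambda$, $B_\Lambda$ extend to complexes $\bar A$, $\bar B$ that are ULA over $S$. The complex $\bar F=\bar A\boxtimes_S\bar B$ is then ULA over $S$ as well.

\subsubsection{Nearby cycles}
Let $i:H\to S$ be a component of the boundary, with equation $t$. Let $j_H:H^\circ\to H$ be the complement of the other components. It suffices to show that $i^*j_*F\in\cP_{d-1}(H)$.

Let $\Psi$ be the nearby cycles functor for the smooth function $t$ on $U\cup H^\circ$, followed by taking invariants under the kernel of the map from inertia to $\mathbb Z_\ell(1)$. If $\gamma$ is a topological generator of $\mathbb Z_\ell(1)$, there is a distinguished triangle
\begin{equation}\label{e:triangle}
j_H^*i^*j_*F\longrightarrow\Psi F\overset{\gamma-1}{\longrightarrow}\Psi F .
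\end{equation}
We claim that the natural morphisms
\begin{equation}\label{e:two}
i^*j_*F\longrightarrow j_{H*}j_H^*i^*j_*F,\qquad \Psi A\boxtimes_{H^\circ}\Psi B\longrightarrow\Psi F
\end{equation}
are invertible. They are defined over $\mathcal O$, so this can be checked after reduction to $\Lambda$.

By (U3), $j_*F_\Lambda=\bar F\otimes j_*\Lambda$. Applying (U3) again on $H$, we see that the first morphism is the tensor product of $\bar F|_H$ with the same morphism for the constant sheaf. The latter is invertible because the boundary has normal crossings.

Since $t$ is smooth, $\bar A$, $\bar B$ and $\bar F$ are ULA over the affine line on $U\cup H^\circ$. So $\Psi A_\Lambda$, $\Psi B_\Lambda$ and $\Psi F_\Lambda$ are their restrictions to $H^\circ$. Hence the second morphism is invertible too.

By \eqref{e:triangle} and \eqref{e:two}, $i^*j_*F$ is, up to a shift, the cone of an endomorphism of $j_{H*}(\Psi A\boxtimes_{H^\circ}\Psi B)$. We have $\dim H\le d-1$, so this complex lies in $\cP_{d-1}(H)$ by induction. \qed

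\section{Proof of Proposition~\ref{p:unit}}\label{s:unit}

We work in $\cQ=\cQ_d$, and write $H^j$ for cohomology with respect to its $t$-structure. Until \S\ref{ss:weight} everything is over $k$. By Proposition~\ref{p:level}(c), $P$ is a direct summand of $A*B$, where $A$ and $B$ are simple perverse sheaves on $X\times Y$ and $Y\times X$, and $\dim Y=d$.

\subsection{A bound on degrees}
The two convolutions through $Y$ agree in $\cQ$. So for $E\in\cQ(X\times X)$ and $M\in\cQ(X\times Y)$, formula \eqref{e:adj} reads
\begin{equation}\label{e:adjA}
\Hom(E*A,M)=\Hom\bigl(E,(M*A^\vee)[c]\bigr).
\end{equation}

\begin{lem}\label{l:amplitude}
Let $E$ and $P'$ be perverse sheaves on $X\times X$, with $P'$ simple of level $d$. Then $E*A$ and $E*P'$ lie in $\cQ^{\le c}$, and $P'\odot E\in\cQ^{\ge-c}$.
\end{lem}

\begin{proof}
Convolution through $Y$ is $t$-exact. So the right side of \eqref{e:adjA} vanishes for $M\in\cQ^{>c}$, which means that $E*A\in\cQ^{\le c}$. Hence $E*A*B\in\cQ^{\le c}$, and the same holds for its summand $E*P$. This argument applies to any $P'$ in place of $P$. The last statement follows by duality.
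\end{proof}

\subsection{Construction of $D$}\label{ss:construct}
Put $V(E)=\Hom(\De,E[c])$. For a simple object $A'$ of the heart of $\cQ(X\times Y)$, the object $A'*A^\vee$ is semisimple by Proposition~\ref{p:level}(b). Taking $E=\De$ in \eqref{e:adjA}, we get
\[
V(A'*A^\vee)=\Hom(A,A').
\]
So $A*A^\vee$ has exactly one simple summand $D$ with $V(D)\ne0$. It has multiplicity one, and it does not occur in $A'*A^\vee$ for $A'\not\cong A$. By \eqref{e:adjA} and Lemma~\ref{l:amplitude},
\begin{equation}\label{e:cosocle}
\Hom\bigl(H^c(D*A),A'\bigr)=\Hom(D,A'*A^\vee),
\end{equation}
and this space has dimension $1$ for $A'\cong A$ and dimension $0$ otherwise.

Let $\iota:D\to A*A^\vee$ be the inclusion. The morphism $\De\to(A*A^\vee)[c]$ adjoint to $\id_A$ factors as $\iota[c]\circ\eta$, with $\eta\in V(D)$. Let $\rho:D*A\to A[-c]$ be adjoint to $\iota$. By naturality of \eqref{e:adjA},
\[
\rho[c]\circ(\eta*A)=\id_A .
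\]
Thus $H^c(D*A)=A\oplus C$ for some $C$. By \eqref{e:cosocle}, $C$ has no simple quotient, so $C=0$. Hence $\eta*A$ induces an isomorphism $A\to H^c(D*A)$.

Now convolve with $B$, which is a $t$-exact operation, and pass to the summand $P$. We conclude that
\begin{equation}\label{e:unit}
\eta*P\ \text{ induces an isomorphism }\ P\longrightarrow H^c(D*P).
\end{equation}
Note that $D$ has level $d$, since it is a nonzero summand of $A*A^\vee$ in $\cQ$.

\subsection{The field of definition of $D$}
Let $D'$ be another simple perverse sheaf of level $d$, with an element $\eta'\in V(D')$ satisfying \eqref{e:unit}. We claim that $D'\cong D$.

By Lemma~\ref{l:amplitude} and \eqref{e:unit}, there is a morphism $(D*P)[c]\to P$ that is left inverse to $\eta*P$. By \eqref{e:adj} it corresponds to a morphism $\lambda:D[c]\to P\odot P^\vee$, and $\lambda\eta$ is the morphism $\De\to P\odot P^\vee$ adjoint to $\id_P$. Define $\lambda'$ in the same way. Then $\lambda\eta=\lambda'\eta'\ne0$.

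Suppose that $D'\not\cong D$. By Lemma~\ref{l:amplitude}, $P\odot P^\vee\in\cQ^{\ge-c}$. So
\[
(\lambda,-\lambda'):(D\oplus D')[c]\longrightarrow P\odot P^\vee
\]
is injective on $H^{-c}$, and its cone $C$ lies in $\cQ^{\ge-c}$. This morphism kills $(\eta,\eta')$, which therefore comes from $\Hom(\De,C[-1])$. But $C[-1]$ is an iterated extension of objects $E[j]$, with $E$ simple of level $d$ and $j<c$. So $\Hom(\De,C[-1])=0$ by Proposition~\ref{p:vanishing}. This contradicts $\eta\ne0$ and proves the claim.

Pullback by Frobenius fixes $P$ and commutes with all our constructions. By the claim it fixes $D$. So $D$ comes from a perverse sheaf over $\F_q$ that is pure of weight $0$. Lemma~\ref{l:amplitude} and \eqref{e:unit} now give the whole proposition, except for the statement about the weight.

\subsection{The weight}\label{ss:weight}
This statement is not affected by extending the finite field, or by changing the structures of weight $0$ on $D$ and $P$. So we may assume that $Y$, $A$, $B$ are defined over $\F_q$, that $A$ and $B$ are pure of weight $0$, and that the geometric constituents of $A*A^\vee$ and $A*B$ are fixed by Frobenius.

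Consider the quotient of the category of mixed complexes over $\F_q$ by those of level less than $d$. Its heart inherits the weight filtration, and its functor to $\cQ$ is $t$-exact and conservative. In this quotient $A*A^\vee$ and $A*B$ are perverse and pure of weight $0$, by Proposition~\ref{p:level}(b). Choosing the structures on $D$ and $P$ suitably, we may assume that $\iota:D\to A*A^\vee$ is defined in it and that $P$ is a quotient of $A*B$.

The adjunction \eqref{e:adj} holds over $\F_q$, so $\iota$ gives a morphism $\rho:D*A\to A\sh{-c}$ over $\F_q$. By \S\ref{ss:construct} it induces an isomorphism
\[
H^c(D*A)\cong A(-c/2).
\]
Hence $H^c(D*A*B)\cong(A*B)(-c/2)$ is pure of weight $c$. By Lemma~\ref{l:amplitude}, the functor $H^c(D*-)$ is right exact on perverse sheaves of level $\le d$. So $H^c(D*P)$ is a quotient of $H^c(D*A*B)$, and it has weight $c$. \qed

\begin{thebibliography}{SFFK}

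\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BD]{BD} M.~Boyarchenko and V.~Drinfeld, \emph{A duality formalism in the spirit of Grothendieck and Verdier}, Quantum Topol. \textbf{4} (2013). Numbering refers to arXiv:1108.6020.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[De1]{fin} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, with an appendix by L.~Illusie, in SGA $4\frac12$, Lecture Notes in Math. \textbf{569} (1977).

\bibitem[De2]{Weil2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[De3]{De12} P.~Deligne, \emph{Finitude de l'extension de $\mathbb Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. \textbf{12} (2012).

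\bibitem[EP]{EP} P.~Etingof and D.~Penneys, \emph{Rigidity of non-negligible objects of moderate growth in semisimple braided categories}, arXiv:2412.17681.

\bibitem[FFK]{FFK} A.~Forey, J.~Fres\'an and E.~Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem[GL]{GL} O.~Gabber and F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. \textbf{83} (1996).

\bibitem[HS]{HS} D.~Hansen and P.~Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. \textbf{3} (2023).

\bibitem[Ka1]{MMP} N.~Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Studies \textbf{159} (2005).

\bibitem[Ka2]{Katz} N.~Katz, \emph{Convolution and equidistribution}, Ann. of Math. Studies \textbf{180} (2012).

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Notes on motives in finite characteristic}, in Algebra, arithmetic, and geometry, vol.~II, Progr. Math. \textbf{270} (2009).

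\bibitem[KW]{KW} T.~Kr\"amer and R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[La]{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra \textbf{109} (1987).

\bibitem[Mc]{McRae} R.~McRae, \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.

\bibitem[Or]{Org} F.~Orgogozo, \emph{Modifications et cycles proches sur une base g\'en\'erale}, Int. Math. Res. Not. (2006).

\bibitem[SFFK]{QST} W.~Sawin, A.~Forey, J.~Fres\'an and E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Ta]{Tao} T.~Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. \textbf{10} (2015).

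\end{thebibliography}

\end{document}
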